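# Scaling function for the conductivity of 2D lattice electrons in an incommensurate magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Kubo conductivity of electrons on the square lattice is studied near the band centre, when the flux per plaquette $\phi$ is a quadratic irrational. We prove that it has a scaling limit jointly in the frequency, the Fermi energy, the temperature and the deviation of the flux from $\phi$. At half filling and zero temperature, the frequency-averaged conductivity is asymptotic to $\omega^{-\gamma}$ times a positive amplitude that is periodic in $\ln\omega$. The exponent $\gamma$ lies strictly between 0 and 1 and equals the exponent of the density of states at $E=0$. For the golden mean, this turns the power law observed numerically by Takahashi, Hatsugai and Kohmoto into an asymptotic formula.

## I. Introduction

Electrons hopping on a plane lattice in a uniform magnetic field form one of the simplest systems with a fractal spectrum [1]. The same model underlies the topological theory of the Hall conductance [2], and it is equivalent to a quasiperiodic chain at its localization transition [3].

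We take the square-lattice Hamiltonian
$$H=-\sum_{\langle ij\rangle}e^{i\theta_{ij}}c_i^\dagger c_j+{\rm h.c.}\tag{1.1}$$
with $\phi$ flux quanta per plaquette. We set $e=\hbar=k_B=1$ and measure $\sigma=\sigma_{xx}$ in units of $e^2/h$. For $\phi=p/q$ there are $q$ Bloch bands, and $\Re\sigma$ consists of a Drude term and interband transitions. For irrational $\phi$ the spectrum is a Cantor set, and this division is lost at low frequency.

Takahashi, Hatsugai and Kohmoto [4] computed $\Re\sigma$ for the Fibonacci approximants of $\tau=(\sqrt5-1)/2$, with the Fermi energy near zero. After averaging over a frequency window they found $\Re\sigma\sim\omega^{-\gamma}$ with $\gamma\simeq0.55$. They related $\gamma$ to the scaling of the spectrum by a dimensional argument, and observed that the curves for different approximants are self-similar. Recent numerical work on the related chain is in Ref. [5].

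Rigorous work has mostly concerned the spreading of wave packets. Bellissard, Guarneri and Schulz-Baldes [6] bounded its exponents from below. Li and You [7] proved that the mean square displacement is $t^{1+o(1)}$ for almost every flux. On the side of renormalization, Koch and Kocić [8] conjectured the scaling factor of the spectrum at $E=0$ for $\phi=\tau$. Koch [9] proved convergence of the scalar products that describe the solutions at exactly zero energy. None of these results gives a limit for the conductivity.

In this paper we prove that such a limit exists. We regard $\Re\sigma(\omega;E_F,T,\phi)$ as a measure in $\omega$. For every quadratic irrational $\phi$ there are numbers $\Lambda>\lambda>1$ such that the following hold with $\gamma=\ln\lambda/\ln\Lambda$.

**(A)** For all real $E_F$ and $s$, all $T\ge0$ and every sequence $s_N\to s$,
$$\lambda^{-N}\,\Re\sigma\big(\Lambda^{-N}\omega;\Lambda^{-N}E_F,\Lambda^{-N}T,\phi+\lambda^{-2N}s_N\big)\to\Sigma(\omega;E_F,T,s).\tag{1.2}$$
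The convergence is against continuous test functions of $\omega$ with compact support, which must exclude $\omega=0$ if $T=0$. The limit obeys
$$\Sigma(\Lambda\omega;\Lambda E_F,\Lambda T,\lambda^2s)=\Lambda^{-\gamma}\,\Sigma(\omega;E_F,T,s).\tag{1.3}$$

**(B)** At the flux $\phi$ and $E_F=0$, the Drude weight tends to zero as $T\to0$. Let $\chi\ge0$ be a continuous window of compact support with $\chi(0)>0$. At $T=0$,
$$\frac1\omega\int_0^\infty\chi(\omega'/\omega)\,\Re\sigma(\omega')\,d\omega'=\frac{F_\chi(\omega)+o(1)}{\omega^{\gamma}}\qquad(\omega\to0),\tag{1.4}$$
where $F_\chi$ is continuous and strictly positive, and $F_\chi(\Lambda\omega)=F_\chi(\omega)$.

**(C)** At the flux $\phi$, the density of states measure satisfies $c\,\epsilon^\gamma\le\mathcal N([-\epsilon,\epsilon])\le C\epsilon^\gamma$ for small $\epsilon$.

In Sec. II we express the conductivity through positive solutions of a chain. In Sec. III we find the scaling of the zero-energy solutions. In Sec. IV we prove (A)–(C). Sec. V compares the results with Ref. [4], and Sec. VI is a summary. Throughout, $C$ and $c$ are positive constants independent of $N$.

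## II. Derivation of the conductivity

In this section the flux is arbitrary. Let $\mathcal T$ be the trace per site, $v_x,v_y$ the velocities, and $1_I$ the spectral projection of $H$ on a set $I$. The current-current correlation measure [10]
$$m(I\times I')=\mathcal T(v_x1_Iv_x1_{I'})\tag{2.1}$$
is finite, positive and symmetric. With $f$ the Fermi function, the Kubo formula is
$$\Re\sigma(\omega)=2\pi^2\iint\frac{f(E)-f(E')}{E'-E}\,\delta(\omega-E'+E)\,dm(E,E').\tag{2.2}$$
For $T>0$ the diagonal $E=E'$ gives the Drude term. For $T=0$ we use (2.2) at $\omega\ne0$.

We work in the chiral gauge [11]. Put $n=n_x+n_y$, and give the phase $2\pi\phi n$ to the bond from $(n_x,n_y)$ to $(n_x,n_y+1)$. A Fourier transformation along $(1,-1)$ and a diagonal unitary transformation give the chains
$$(H_\theta\psi)_n=b_n\psi_{n+1}+b_{n-1}\psi_{n-1},\qquad b_n=2|\cos\pi(\theta+n\phi)|.\tag{2.3}$$
The trace $\mathcal T$ becomes the average $\langle\cdot\rangle$ of a diagonal element over $\theta\in[0,1]$. We discard the countable set of $\theta$ for which some $b_n$ vanishes.

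The velocity along the chain is $v=i[H_\theta,\hat n]=v_x+v_y$. A quarter turn preserves $H$ up to gauge and sends $(v_x,v_y)$ to $(v_y,-v_x)$ (cf. [6,7]). The cross terms therefore cancel, and (2.1) with $v$ in place of $v_x$ equals $2m$.

Write $Y[E,E']=(Y(E)-Y(E'))/(E-E')$. For $Y_1,Y_2$ analytic near the real axis,
$$\iint Y_1[E,E']\,Y_2[E,E']\,dm=\sum_{n>0}n^2\big\langle Y_1(H_\theta)_{0n}\,Y_2(H_\theta)_{0n}\big\rangle,\tag{2.4}$$
because both sides equal $-\frac12\mathcal T([Y_1(H),\hat n][Y_2(H),\hat n])$. For the functions $r_z(E)=1/(E-z)$ the left side is
$$K(z,z')=\iint\frac{dm}{(E-z)(E'-z)(E-z')(E'-z')}.\tag{2.5}$$

The transform $K$ determines any symmetric measure for which it converges absolutely. Indeed, $D=(z-z')^2K$ satisfies
$$D(z,z')-D(\bar z,z')-D(z,\bar z')+D(\bar z,\bar z')=8\iint\Im r_z(E)\,\Im r_{z'}(E')\,dm,\tag{2.6}$$
and the right side is the double Poisson integral of $m$. By analyticity it suffices to know $K$ at imaginary arguments.

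Choose $u_n>0$ with $b_nu_nu_{n+1}=1$. Up to signs, its even and odd parts are the two zero-energy solutions. At energy $i\eta$ with $\eta>0$, write the solutions that decay to the right and to the left as $(-i)^nu_nA_n$ and $i^nu_nB_n$. Then
$$A_{n-1}-A_{n+1}=\eta u_n^2A_n,\qquad B_{n+1}-B_{n-1}=\eta u_n^2B_n.\tag{2.7}$$
These are the equations of a string [12] with masses $u_n^2$. They have real coefficients, and summation gives
$$A_lA_{l+1}=\eta\sum_{n>l}u_n^2A_n^2,\qquad B_kB_{k+1}=\eta\sum_{n\le k}u_n^2B_n^2.\tag{2.8}$$
Hence $A$ and $B$ can be taken positive. The Green function $G_{i\eta}=(H_\theta-i\eta)^{-1}$ is, for $n\le n'$,
$$G_{i\eta}(n,n')=i(-i)^{n'-n}g_\eta(n,n'),\qquad g_\eta(n,n')=\frac{u_nB_nu_{n'}A_{n'}}{W}>0,\tag{2.9}$$
where $W=B_kA_{k+1}+B_{k+1}A_k$ does not depend on $k$.

For $k\le l$ define
$$S^\pm_{kl}=S^\pm_{lk}=\sum_{n\le k}\sum_{n'>l}(\pm1)^{n'-n}g_\eta(n,n')\,g_{\eta'}(n,n').\tag{2.10}$$
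Since $\sum_{l\in\mathbb Z}(n-|l|)_+=n^2$, Eq. (2.4) becomes
$$K(i\eta,\mp i\eta')=\pm\sum_{l\in\mathbb Z}\langle S^\pm_{0l}(\eta,\eta')\rangle.\tag{2.11}$$

We need two inequalities. First, (2.8) and $W^2\ge4B_kB_{k+1}A_kA_{k+1}$ give
$$\eta^2S^+_{kl}(\eta,\eta)\le\frac{A_lA_{l+1}}{4A_kA_{k+1}}\qquad(k\le l).\tag{2.12}$$

Second, let $A^e(k)$ and $A^o(k)$ be the members of the pair $(A_k,A_{k+1})$ with even and odd index. Let $M^e$ and $M^o$ be the sums of $u_n^2$ over the even and odd sites in $(k,l]$. For a nonnegative solution both components decrease, so
$$A^o(k)\ge A^o(l)+\eta M^eA^e(l),\qquad A^e(k)\ge A^e(l)+\eta M^oA^o(l).$$
For two nonnegative solutions, the quantity $\Phi=A^e\tilde A^o+A^o\tilde A^e$ therefore obeys
$$\Phi(k)\ge(1+\eta^2M^eM^o)\,\Phi(l).\tag{2.13}$$
Thus the product $M^eM^o$ converts lengths into energies, as in Ref. [13].

## III. Zero-energy solutions for the irrational flux

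### Blocks

Group the sites into cells $\{2k,2k+1\}$, and put $a_k=b_{2k}^2$ and $d_k=b_{2k+1}^2$. Passing to the next cell shifts $\theta$ by twice the flux. With $u_0=1$ we have $u_{2k}^2=\prod_{j<k}a_j/d_j$ and $u_{2k+1}^2=1/(a_ku_{2k}^2)$. For the block of cells $0\le k<Q$ this gives
$$M^e=Z^e/d,\qquad M^o=Z^o/a,\qquad a=\prod_ka_k,\qquad d=\prod_kd_k,\tag{3.1}$$
$$Z^e=\sum_k\prod_{j<k}a_j\prod_{j\ge k}d_j,\qquad Z^o=\sum_k\prod_{j<k}d_j\prod_{j>k}a_j.\tag{3.2}$$
If the block is cut into consecutive sub-blocks $r$, then $Z=Z^e$ satisfies
$$Z=\sum_rw_rZ^{(r)},\qquad w_r=\prod_{r'<r}a^{(r')}\prod_{r'>r}d^{(r')}.\tag{3.3}$$
The same holds for $Z^o$ with $a$ and $d$ interchanged, and everything proved below for $Z^e$ applies to it.

Now let $\phi$ be a quadratic irrational. The continued fraction of $\alpha=2\phi$ is eventually periodic. We can therefore choose pairs of consecutive convergents $P_{N,i}/Q_{N,i}$, $i=0,1$, that pass from $N$ to $N+1$ through a fixed matrix $U\in SL(2,\mathbb Z)$ with positive entries. Taking a multiple of the period, we arrange that $U\equiv1\pmod 2$. If $\lambda$ is the larger eigenvalue of $U$, then
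$$Q_{N,i}\alpha-P_{N,i}=\delta_i\lambda^{-N},\qquad Q_{N,i}\lambda^{-N}=\ell_i+O(\lambda^{-2N}),\tag{3.4}$$
and we may assume $\delta_0>0>\delta_1$.

A block of *level* $N$ and *type* $i$ has $Q_{N,i}$ cells, flux $\phi+s\lambda^{-2N}$ and phase $\theta=x\lambda^{-N}$. Its quantities $a,d,Z$ are entire functions of $(x,s)$. A block of level $N+1$ splits into $U_{i0}$ blocks of type 0 and $U_{i1}$ blocks of type 1, all of level $N$. The $r$-th has the arguments
$$(x_r,\ s/\lambda^2),\qquad x_r=x/\lambda+\xi_r+c_{N,r}s.\tag{3.5}$$
Here $\xi_r$ is the sum of the $\delta$'s of the preceding sub-blocks, and the real numbers $c_{N,r}$ converge as $N\to\infty$. Splitting $p$ times gives the sub-blocks of *depth* $p$.

Fix $\rho>\max|\delta_i|$ large and $s_0$ small, so that (3.5) maps $\mathcal D=\{|x|\le\rho,\ |s|\le s_0\}\subset\mathbb C^2$ into a smaller polydisc. We shall decrease $s_0$ finitely many times, and $N$ is always large.

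### Limit of the products

We show that $a$ and $d$ converge as $N\to\infty$, with error $O(\lambda^{-N/3})$ on compact sets of $(x,s)$. Limits of this kind are known [9,14]. We follow the method of Ref. [14], since we need the rate and the dependence on $s$.

Let $P/Q$ be the convergent of the block and $P'/Q'$ the other one of its level. Write twice the flux as $P/Q+\Delta/Q^2$. Both products run over the factors
$$4\cos^2\pi\big(\theta+\kappa P/Q+\kappa\Delta/Q^2\big),$$
with $\kappa=k$ for $a$ and $\kappa=k+\frac12$ for $d$.

Choose $\nu\in\mathbb Z+\frac12$ so that $j=\kappa P-\nu Q$ lies in $(-Q/2,Q/2]$. Then $j$ runs over $Q$ consecutive points of $j_0+\mathbb Z$, where $j_0\in\{0,\frac12\}$. The factor becomes
$$4\sin^2\frac{\pi(j+y+\Delta e_j)}{Q},\qquad y=Q\theta+\frac\Delta2,\qquad e_j=\frac\kappa Q-\frac12.$$

In the basis of the two convergents, $(\kappa,\nu)=\pm j(Q',P')+\zeta(Q,P)$ with $2\zeta\in\mathbb Z$. Hence $e_j=\{\pm jQ'/Q+\zeta\}-\frac12$, where the braces denote the fractional part. The sign, $j_0$ and $\zeta\bmod1$ do not depend on $N$, because $U\equiv1\pmod2$ and $\det U=1$. If $j=0$, then $\zeta\notin\mathbb Z$, because $\nu\notin\mathbb Z$.

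By (3.4), $Q'/Q=\beta+O(Q^{-2})$ with $\beta$ a quadratic irrational. So $\pm j\beta+\zeta$ stays at a distance $c/(1+|j|)$ from the integers. For $|j|\le Q^{1/2}$ it follows that
$$e_j=\bar e_j+O(|j|Q^{-2}),\qquad\bar e_j=\{\pm j\beta+\zeta\}-\tfrac12.$$
Moreover, $Q'/Q$ has bounded partial quotients. By the Denjoy–Koksma inequality, sums of $n$ consecutive $e_j$ or $\bar e_j$ are $O(\ln(n+1))$.

Divide the product by its value at $\Delta=0$ with $y$ fixed, which is $4\sin^2\pi(y+j_0)$. Take $y$ on a large circle that avoids the points $-j$. For large $|j|$, the logarithm of the $j$-th ratio is
$$2\Delta e_j\,\frac\pi Q\cot\frac{\pi(j+y)}Q+O(j^{-2}).$$
By partial summation, the terms with $|j|>Q^{1/2}$ contribute $O(Q^{-1/2}\ln Q)$. In the remaining factors we may replace $e_j$ by $\bar e_j$ and the sines by their arguments, with total error $O(Q^{-1})$. The product is therefore
$$4\sin^2\pi(y+j_0)\prod_{j\in j_0+\mathbb Z}\Big(1+\frac{\Delta\bar e_j}{j+y}\Big)^2+O(Q^{-1/2}\ln Q).\tag{3.6}$$
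The maximum principle extends this to the inside of the circle. By (3.4), $\Delta\to\ell_i\delta_i+2s\ell_i^2$ and $y\to\ell_ix+\Delta/2$ at the rate $\lambda^{-2N}$, which proves the claim.

For no $s$ do the limits vanish identically in $x$. After a slight change of $\rho$, they have no zeros on $|x|=\rho$ for $|s|\le s_0$.

### Position of the zeros

Let $s=0$. The bond $n$ vanishes at $\theta\equiv\frac12-n\phi$, and ${\rm dist}(n\phi,\mathbb Z)\ge c/|n|$ for $n\ne0$. This has two consequences for a block of level $N$.

(i) In the variable $x$, zeros of different bonds are at least $c$ apart, and all are at least $c$ away from $x=0$.

(ii) A bond with a zero in $|x|\le\rho+1$ is at least $c\lambda^N$ sites from both ends of the block. Indeed, $2n\phi$ is then within $C\lambda^{-N}$ of an integer, and by (3.4) so is $2(n-2Q)\phi$.

By Hurwitz's theorem these facts pass to the limit. For $x\in[-\rho,\rho]$ and any depth, at most one of the limiting factors $a^{(r)},d^{(r)}$ vanishes. Its sub-block is not contained in the first or the last fraction $c$ of the block. By (3.3), *all sub-blocks contained in one of these two end fractions have $w_r(x)>0$.*

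### Transfer operator

Consider pairs $h=(h_0,h_1)$ of functions that are holomorphic in $|x|<\rho$, continuous up to the boundary, and real on the real axis. With the limiting weights at $s=0$ and depth one, define
$$(\mathcal Lh)_i(x)=\sum_rw_r(x)\,h_{i(r)}(x/\lambda+\xi_r),\tag{3.7}$$
where $i(r)$ is the type of the sub-block $r$. This operator is compact in the supremum norm. It preserves the cone of pairs that are nonnegative on $[-\rho,\rho]$.

We use the Krein–Rutman theorem [15, Theorem 6.3] in the following form. *Suppose that a compact operator preserves a closed pointed convex cone with interior, and that each nonzero vector of the cone is mapped into the interior by some power. Then the spectral radius is a positive, algebraically simple eigenvalue with an interior eigenvector, and the rest of the spectrum lies in a smaller disc.*

The hypothesis holds here. A nonzero $h$ in the cone has a component with only finitely many zeros in the smaller disc that contains the points $x_r$. The power $\mathcal L^p$ is the sum (3.7) over depth $p$. The end fractions contain arbitrarily many sub-blocks of each type as $p$ grows, and their $x_r$ are distinct because $\alpha$ is irrational. Hence $\mathcal L^ph>0$ on $[-\rho,\rho]$ for large $p$.

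Let $\Lambda_e$ be the leading eigenvalue and $h$ the positive eigenfunction. The corresponding eigenvalue for $Z^o$ is denoted by $\Lambda_o$.

### Limit of the masses

For the true weights of level $N$ and $(x,s)\in\mathcal D$, Eq. (3.6) and the positivity of $h$ give
$$\sum_r|w_r(x,s)|\,h_{i(r)}(\Re x_r)\le\Lambda_eh_i(\Re x)\big[1+C\big(|\Im x|+|s|+\lambda^{-N/3}\big)\big].\tag{3.8}$$
After $p$ applications of (3.5), $|\Im x|+|s|=O(\lambda^{-p})$. So the product of the brackets stays bounded when (3.8) is iterated. If $\tilde Z_N$ is the sum of the absolute values of the terms in (3.2), we obtain
$$\tilde Z_N\le C\Lambda_e^N\quad\text{on }\mathcal D.\tag{3.9}$$

At $s=0$ the recursion is $Z_{N+1}=\mathcal L_NZ_N$ with $\|\mathcal L_N-\mathcal L\|=O(\lambda^{-N/3})$. The sequence $\Lambda_e^{-N}Z_N$ is bounded and the errors are summable. By the spectral gap, it converges to a multiple of $h$.

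This multiple is positive. At a large level $N_0$ and for real $x$, at most one bond vanishes, and by (ii) it is not an end bond. So the first or the last term of (3.2) is positive, and $Z_{N_0}\ge ch$. Since $\mathcal L_Nh\ge\Lambda_e(1-C\lambda^{-N/3})h$ on $[-\rho,\rho]$, it follows that $Z_N\ge c\Lambda_e^Nh$.

For $s\ne0$, Eq. (3.9) and the Schwarz lemma give $\Lambda_e^{-N}[Z_N(x,s)-Z_N(x,0)]=O(s)$, uniformly in $N$. Split the block to depth $p$. The sub-blocks have the parameter $s\lambda^{-2p}$, their weights converge, and $\Lambda_e^{-p}\sum_r|w_r|\le C$ by (3.8). The oscillation of $\Lambda_e^{-N}Z_N(x,s)$ as $N\to\infty$ is therefore $O(\lambda^{-2p})$ for every $p$. Hence
$$\Lambda_e^{-N}Z^e_{N,i}\to h^e_i(x,s),\qquad\Lambda_o^{-N}Z^o_{N,i}\to h^o_i(x,s)\tag{3.10}$$
uniformly on $\mathcal D$. For small $s_0$, the limits are positive at the real points of $\mathcal D$.

The mass does not concentrate at a point. The share of $M^e$ carried by a sub-block of depth $p$ tends to
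$$\frac{w_r\,h^{e}_{i(r)}(x_r,s\lambda^{-2p})}{\Lambda_e^p\,h_i^e(x,s)}.$$
At $s=0$ and some depth $p_0$, at least two shares are positive for every $x$. By compactness, all shares at this depth are at most $1-c$ for real $(x,s)\in\mathcal D$. Shares multiply under repeated splitting, so *the largest share tends to zero as $p\to\infty$.*

### The exponent

Define $\Lambda=(\Lambda_e\Lambda_o)^{1/2}$. Since $a$ and $d$ are bounded, (3.1) and (3.10) give
$$M^eM^o\ge c\Lambda^{2N}\tag{3.11}$$
for every block of level $N$ with real $(x,s)\in\mathcal D$.

At $x=s=0$ the limits of $a$ and $d$ are nonzero by (i), so also $M^eM^o\le C\Lambda^{2N}$. On the other hand, the Cauchy–Schwarz inequality gives
$$(M^eM^o)^{1/2}\ge\sum_{k<Q}u_{2k}u_{2k+1}=\sum_{k<Q}\frac1{2|\cos\pi k\alpha|}\ge cQ\ln Q.$$
The last step uses $|k\alpha-kP/Q|\le1/Q$. Thus $\Lambda^N\ge cN\lambda^N$, and $\Lambda>\lambda$. We conclude that
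$$\gamma=\frac{\ln\lambda}{\ln\Lambda}=\lim_{N\to\infty}\frac{2\ln Q_{N,0}}{\ln(M^eM^o)|_{x=s=0}}\in(0,1).\tag{3.12}$$

## IV. Scaling limit of the conductivity

Let the flux be $\phi+s_N\lambda^{-2N}$ with $s_N\to s$. We may assume $|s_N|\le s_0$, because replacing $N$ by $N-p$ divides $s_N$ by $\lambda^{2p}$.

The numbers $\delta_{N,i}=\delta_i+2s_NQ_{N,i}\lambda^{-N}$ still have opposite signs. Put $J_N=[\delta_{N,1},\delta_{N,0})$, with limit $J$. We use the standard two-tower decomposition of a rotation. Under the shift of $\theta$ by twice the flux, a point $x\in J_N$ returns to $J_N$ after $Q_{N,0}$ steps if $x<0$, and after $Q_{N,1}$ steps if $x\ge0$. The iterates before the return cover the circle once.

Hence every chain is a concatenation of blocks of level $N$ with phases in $J_N$. Apply (2.13) and (3.11) to each block, and use (2.12) and the Cauchy–Schwarz inequality. For fixed $\eta,\eta'>0$ this gives, uniformly in $\theta$,
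$$\Lambda^{-2N}\big|S^\pm_{kl}(\Lambda^{-N}\eta,\Lambda^{-N}\eta')\big|\le Ce^{-c|k-l|/\lambda^N}.\tag{4.1}$$

### Uniform bounds

For complex $\eta$, the determinant of $\eta+iH_\theta$ on a sequence of cells is the lower right entry of the ordered product of the matrices
$$\begin{pmatrix}d_k&\eta d_k\\ \eta&a_k+\eta^2\end{pmatrix}.\tag{4.2}$$
Over one block this product is ${\rm diag}(d,a)$ times the product of the factors
$$\begin{pmatrix}1&\eta u_n^2\\0&1\end{pmatrix}\quad(n\text{ even}),\qquad\begin{pmatrix}1&0\\ \eta u_n^2&1\end{pmatrix}\quad(n\text{ odd}).$$

Conjugate by the constant diagonal matrix that multiplies the even masses by $(\Lambda_o/\Lambda_e)^{N/2}$ and divides the odd ones by it. On $|x|=\rho$ the functions $a,d$ are bounded away from zero, so (3.9) gives $\sum_n|u_n^2|\le C\Lambda^N$. The block product is thus bounded by a constant $C_R$ when $|\eta|\le R\Lambda^{-N}$. It is entire in $x$, so the bound holds for all $|x|\le\rho$.

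For nonreal $z$, the function $\Gamma(z)=\int\ln|E-z|\,d\mathcal N(E)$ is the limit per site of $\langle\ln|\det(H_\theta-z)|\rangle$ on long intervals. It is nonnegative, because $|\det|\ge|\Im z|\prod b_n$ and $\langle\ln b_n\rangle=0$. Hence
$$0\le\Gamma(z)\le C_R\lambda^{-N}\qquad(|z|\le R\Lambda^{-N}).\tag{4.3}$$
Put $\epsilon=\Lambda^{-N}$. Following Craig and Simon [16], we compare two points on a vertical line. For $|E|\le R\epsilon$ and $0<\delta\le\frac12$,
$$\tfrac12\ln(1/\delta)\;\mathcal N([E-\delta\epsilon,E+\delta\epsilon])\le\Gamma(E+i\epsilon)-\Gamma(E+i\delta\epsilon)\le C_R\lambda^{-N}.\tag{4.4}$$

Next we bound the velocity. By (4.1), the part of $G_{i\epsilon}$ that connects two blocks $p$ places apart has norm at most $C\epsilon^{-1}e^{-cp}$. The operator $\hat n$ differs by $O(\lambda^N)$ from one that is constant on each block. It follows that
$$\|G_{i\epsilon}vG_{i\epsilon}\|=\|[G_{i\epsilon},\hat n]\|\le C\lambda^N/\epsilon.$$
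For $I'=[-R\epsilon,R\epsilon]$ this gives $\|1_{I'}v1_{I'}\|\le C_R\epsilon\lambda^N$. Therefore
$$m(I\times I')\le C_R\,\epsilon^2\lambda^{2N}\mathcal N(I)\qquad(I\subset I').\tag{4.5}$$

Define the rescaled measure
$$m_N(\cdot)=\Lambda^{(2-\gamma)N}m(\Lambda^{-N}\,\cdot).$$
Eqs. (4.4) and (4.5) give, for $|E|\le R-1$,
$$m_N([E-\delta,E+\delta]\times[-R,R])\le\frac{C_R}{\ln(1/\delta)}.\tag{4.6}$$
Applying them at the lower levels, and using the finiteness of $m$ for the largest $R$, we also get
$$m_N([-R,R]^2)\le CR^{2-\gamma}\qquad(R\ge1).\tag{4.7}$$
If $s_N=0$, the higher levels are available too, and (4.7) holds for all $R>0$.

### Convergence

Fix $x\in J$ and normalize $u_0^2=(\Lambda_o/\Lambda_e)^{N/2}$. Outside a countable set of $x$, the type of each block of the chain stabilizes, its phase converges, and its limiting $a$ and $d$ are nonzero. Consider the measures
$$\mu_N^{e}=\Lambda^{-N}\sum_{n\ \rm even}u_n^2\,\delta_{n/\lambda^N},\qquad\mu_N^{o}=\Lambda^{-N}\sum_{n\ \rm odd}u_n^2\,\delta_{n/\lambda^N}.$$
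By Sec. III, the mass of every sub-block converges, and the largest share in a block tends to zero with the depth. Hence $\mu_N^{e,o}$ converge on bounded intervals to measures $\mu^{e,o}$ without atoms. The product of the two limiting masses of each block is at least $c$.

At energy $i\eta\Lambda^{-N}$ and position $t=n/\lambda^N$, Eq. (2.7) goes over into the string equation
$$dA^e=-\eta A^o\,d\mu^o,\qquad dA^o=-\eta A^e\,d\mu^e,\tag{4.8}$$
with the opposite signs for $B$. Solutions with convergent initial data converge locally uniformly. To see this, iterate the equation. The resulting series is dominated by an exponential series, and each iterated integral converges because the limiting measures have no atoms.

Normalize the decaying solution by $A^e(0)+A^o(0)=1$. Any limit point is a nonnegative solution of (4.8). For two such solutions, (2.13) remains valid and forces $\Phi(t)\to0$ as $t\to\infty$. Their Wronskian is constant and bounded by $\Phi$, so they coincide. Hence $A$ converges, and so does $B$.

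Both components of the limit are strictly positive. If $A^o(t)=0$, then beyond $t$ the component $A^o$ vanishes and $A^e$ is a nonzero constant. This contradicts (4.8), since every block has positive mass. The other components are treated in the same way, so $W$ has a positive limit.

The tails of the sums in (2.10) are uniformly small by (2.8) and (2.13). If $k/\lambda^N\to t$ and $l/\lambda^N\to t'\ge t$, then $\Lambda^{-2N}S^\pm_{kl}$ tends to
$$\mathcal S^\pm(t,t';x)=\frac1{WW'}\int_{-\infty}^t\big(B^eB'^e\,d\mu^e\pm B^oB'^o\,d\mu^o\big)\int_{t'}^\infty\big(A^eA'^e\,d\mu^e\pm A^oA'^o\,d\mu^o\big).\tag{4.9}$$
Here the primed solutions belong to $\eta'$, and we extend $\mathcal S^\pm$ symmetrically in $t,t'$.

In (2.11), average over the two sites of a cell and use the two towers to write the $\theta$ average as an integral over $J_N$. The transform (2.5) of $m_N$ is then a Riemann sum, dominated by (4.1). Consequently
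$$K_N(i\eta,\mp i\eta')\to\pm\frac12\int_Jdx\int_0^{2\ell(x)}dt\int_{-\infty}^\infty dt'\,\mathcal S^\pm(t,t';x),\tag{4.10}$$
where $\ell(x)=\ell_0$ for $x<0$ and $\ell(x)=\ell_1$ for $x\ge0$.

By (4.7), every subsequence of $m_N$ has a vague limit point. The same bound shows that integrals of continuous functions of order $(1+|E|+|E'|)^{-2}$ converge along with it. All limit points therefore have the transform (4.10), and by (2.6) they are equal. Thus $m_N$ converges to a measure $m_s$.

This measure is nonzero, because $\mathcal S^+>0$. By (4.6) it gives no mass to horizontal or vertical lines. Comparing the levels $N$ and $N+1$ for the same flux gives
$$m_{\lambda^2s}(\Lambda\,\cdot)=\Lambda^{2-\gamma}m_s(\cdot).\tag{4.11}$$

### The conductivity

The left side of (1.2) is (2.2) with $m_N$ in place of $m$. Integrate it against a test function of $\omega$. For $T>0$ the resulting function of $(E,E')$ is continuous and decays exponentially. For $T=0$ it is bounded, has compact support, and is continuous off the lines $E=E_F$ and $E'=E_F$, which carry no mass of $m_s$. In both cases the integral converges, and
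$$\Sigma(\omega;E_F,T,s)=2\pi^2\iint\frac{f(E)-f(E')}{E'-E}\,\delta(\omega-E'+E)\,dm_s.\tag{4.12}$$
Together with (4.11), this proves (A).

From now on the flux is $\phi$ and $E_F=0$. Since $m_0\neq0$, Eq. (4.11) shows that every neighbourhood of the origin has positive $m_0$ mass. Eq. (4.5) then gives the lower bound in (C), and (4.4) gives the upper bound.

For $|E-E'|\le T$ the Fermi factor in (2.2) is at most $CT^{-1}e^{-|E|/T}$. By (4.7), the weight of $\Re\sigma$ in $[-T,T]$ is at most $CT^{1-\gamma}$. So the Drude weight vanishes as $T\to0$.

At $T=0$, a dyadic sum of (4.7) shows that the frequencies in $(0,\delta)$ carry a rescaled weight of at most $C\delta^{1-\gamma}$, uniformly in $N$. Thus (1.2) extends to test functions on $[0,\infty)$ that do not vanish at zero. The convergence is uniform for the compact family $\chi(\cdot/\omega)$ with $1\le\omega\le\Lambda$. This gives (1.4) with the continuous amplitude
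$$F_\chi(\omega)=\omega^{\gamma-1}\int_0^\infty\chi(\omega'/\omega)\,\Sigma(\omega';0,0,0)\,d\omega'.\tag{4.13}$$
It is periodic by (1.3).

It remains to show that $F_\chi>0$. By scaling, it suffices to show that $m_0$ has mass in the quadrants $EE'<0$. Put
$$Y_{\eta_1,\eta_2}(E)=\int_{\eta_1}^{\eta_2}\frac{E\,d\eta}{E^2+\eta^2}.$$
By (2.9), for $n>0$,
$$Y_{\eta_1,\eta_2}(H_\theta)_{0n}=\sin\frac{\pi n}2\int_{\eta_1}^{\eta_2}g_\eta(0,n)\,d\eta.$$
The sign does not depend on the interval, and the modulus grows with it. Apply (2.4) to the rescaled functions and let $N\to\infty$. For $\eta_1\le1$ and $\eta_2\ge2$ we find
$$\iint Y_{\eta_1,\eta_2}[E,E']\,Y_{1,2}[E,E']\,dm_0\ge\iint Y_{1,2}[E,E']^2\,dm_0>0.\tag{4.14}$$
The last inequality holds because, on the square $(-1,1)^2$,
$$Y_{1,2}[E,E']=\int_1^2\frac{(\eta^2-EE')\,d\eta}{(E^2+\eta^2)(E'^2+\eta^2)}>0.$$

Let $r=|E|+|E'|$. The bounds $|Y_{\eta_1,\eta_2}|\le\pi/2$ and $|Y'_{\eta_1,\eta_2}(E)|\le1/(2|E|)$ give $|Y_{\eta_1,\eta_2}[E,E']|\le C/r$. The integrand on the left of (4.14) is therefore at most $C/[r(1+r)]$. This is integrable by (4.7), since $0<\gamma<1$.

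Now let $\eta_1\to0$ and $\eta_2\to\infty$. Then $Y_{\eta_1,\eta_2}\to\frac\pi2\,{\rm sgn}\,E$, and the integrand tends to zero wherever $EE'>0$. The axes have no mass, so (4.14) forces $m_0(\{EE'<0\})>0$. This completes the proof of (B).

## V. Discussions

For the golden mean, $2\tau=[1;4,4,\dots]$, and we can take
$$U=\begin{pmatrix}1&4\\4&17\end{pmatrix},\qquad\lambda=\tau^{-6}.$$
The Fibonacci approximants $\phi_l=p_l/q_l$ satisfy $q_l^2|\phi_l-\tau|\to1/\sqrt5$. Along $l=l_0+6N$ they are thus of the form $\tau+s_N\lambda^{-2N}$ with $s_N$ convergent, and $q_l/\lambda^N$ has a positive limit.

Statement (A) then says that $\Re\sigma/q_l$ converges as a measure in the variable $q_l^{1/\gamma}\omega$. This accounts for the self-similar interband curves of Ref. [4]. It also fixes the power of $q_l$ at exactly 1, where the numerical value was $0.99\pm0.02$.

At the irrational flux, a sharp frequency window lies between two continuous ones. By (B), the sharp average is bounded above and below by multiples of $\omega^{-\gamma}$. Eq. (1.3) extends this power law to $\omega/T$ scaling, and shows that a flux detuning $\delta\phi$ acts at the energy scale $|\delta\phi|^{1/(2\gamma)}$. Power laws with periodic modulation also arise for one-particle spectral kernels on fractals [17]. Here they govern a two-particle correlation.

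By (C), $\gamma$ is the local exponent of the density of states at $E=0$. Ref. [4] estimated the spectral exponent $1/\gamma$ as $1.8285\pm0.0006$. The conjecture of Ref. [8] amounts to saying that $\Lambda=196.29\ldots$ is the largest root of $z^4-196z^3-58z^2-4z+1$, which would give $\gamma=0.5469$. We have characterized $\gamma$ by (3.7) and (3.12), but we have not evaluated it.

The scaling function is universal in the following sense. The matrix $U$ fixes the vectors $\ell$ and $\delta$ up to reciprocal factors, since they are its eigenvectors and $\ell_1\delta_0-\ell_0\delta_1=1$. The products (3.6) depend in addition only on the parities of the convergents. The initial part of the continued fraction enters the masses only through the constants that multiply the two eigenfunctions. Fluxes with the same $U$ and the same parities therefore have the same $\gamma$, and the same $\Sigma$ up to the units of conductivity, energy and $s$.

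Some questions remain open. We have not decided whether $F_\chi$ is constant, or whether $\Sigma$ has a density in $\omega$. The Drude weight of the rational approximants is included in (A) for $T>0$, but we have not treated it at $T=0$. The method needs the explicit zero-energy solutions, so it covers only Fermi energies in the scaling neighbourhood of the band centre.

## VI. Summary

We have written the longitudinal conductivity of the square-lattice model in terms of a string whose masses are the squared zero-energy solutions. For every quadratic irrational flux, two positive transfer operators show that the rescaled masses converge. The current-current correlation measure then converges to a limit determined by (4.9) and (4.10).

This gives the scaling function (4.12) for the dependence on frequency, Fermi energy, temperature and flux. At half filling and zero temperature it gives the law $F_\chi(\omega)/\omega^\gamma$, with a positive log-periodic amplitude and with $\gamma$ equal to the exponent of the density of states.
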